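\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\mbi}{\mathbf{i}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\mrd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mcE}{\mathcal{E}}
\newcommand{\mcG}{\mathcal{G}}
\newcommand{\mcN}{\mathcal{N}}
\newcommand{\mcR}{\mathcal{R}}
\DeclareMathOperator{\rk}{rk}

\title{Masslessness of the two-flavour Abelian Higgs model at $\theta=\pi$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the 2D lattice Abelian Higgs model with two flavours, Villain action and topological angle $\theta=\pi$, which is a regularisation of the $O(3)$ sigma model with a $\theta$-term. We prove Haldane's prediction that this model is massless. On the triangular lattice, for every gauge coupling and every sufficiently large hopping parameter, the gauge-invariant two-point function obeys a power-law lower bound on large tori, and none of its infinite volume limits decays exponentially. The main step is a coupling between the reflection clusters of a two-layer height function at consecutive levels. It uses neither integrability nor the FKG inequality.
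\\[.4em]
\noindent{\small\textit{Keywords:} Abelian Higgs model, $\theta$-term, Haldane's conjecture, loop expansion, height functions, reflection positivity}\\
\noindent{\small\textit{MSC classification:} 81T25, 82B20, 60K35.}
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In two dimensions, the action of the Abelian Higgs model can be supplemented by a topological term. The resulting theory is described formally by the complex weight $e^{-S(A,\Phi)}\mathcal{D}A\,\mathcal{D}\Phi$, where
\[
S(A,\Phi)=\int \Big(\frac{1}{2\lambda}|\mathrm{d}A|^2+|\mathrm{d}_A\Phi|^2+V(|\Phi|)\Big)-\frac{\mbi\theta}{2\pi}\int \mathrm{d}A
\]
and $A$ is a $U(1)$-connection. We are interested in the case of two flavours, in which $\Phi$ takes values in $\C^2$. If $V$ has a deep minimum at $|\Phi|=1$, the theory reduces to the $O(3)$, or $\C P^1$, sigma model with topological angle $\theta$. Haldane's conjecture \cite{Hal83}, in its field theoretic form \cite{AH87,SR90}, states that this model is massive at $\theta=0$ and massless at $\theta=\pi$. The two theories have the same perturbation series.

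The rigorous study of the Abelian Higgs model goes back to Brydges--Fr\"ohlich--Seiler \cite{BFS81}. Chandra--Chevyrev \cite{CC22} derived a loop expansion for Higgs fields with any number of components and used it to prove ultraviolet stability of the gauge field for the Villain action. Recent constructions in the continuum include \cite{BCCKM26} and, for non-Abelian groups, \cite{BCHZ26}. These works are concerned with the existence of the theory. On the massive side of Haldane's conjecture, exponential decay for the nearest-neighbour $O(3)$ model was proved this year \cite{OAI26a,DHY26}, as was the gap of the spin-one chain \cite{OAI26b}.

At $\theta=\pi$, masslessness is supported by simulations \cite{BPW95,SGG20}. There is also an anomaly argument \cite{KSTZ17}, parallel to the Lieb--Schultz--Mattis theorem \cite{LSM61,AL86}, according to which the theory is either massless or breaks charge conjugation. This leaves the conjecture undecided, since the second alternative is the one expected for a heavy Higgs field and for three or more flavours. We know of no earlier proof that the first alternative occurs for a sigma model or a Higgs model with a $\theta$-term.

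In this paper, we give such a proof for the Villain discretisation of \cite{GGS18,SGG20}, with a Higgs field of unit length, on the triangular lattice. Let $\Lambda$ be a torus of side $L$. For a gauge field $g$ and $\phi\colon\Lambda\to S^3\subset\C^2$, we set
\begin{equation}\label{eq:model}
\langle f\rangle_L\propto\int f(g,\phi)\prod_{p}Q(g(\partial p))\prod_{xy}e^{\kappa\operatorname{Re}(\phi_x,g_{xy}\phi_y)}\mrd g\mrd\phi\;,
\qquad \langle 1\rangle_L=1\;,
\end{equation}
where the products are over plaquettes and unoriented edges, and
\[
Q(e^{\mbi F})=\sum_{n\in\Z}\exp\Big(-\frac{(F+2\pi n)^2}{2\lambda}+\frac{\mbi\theta}{2\pi}(F+2\pi n)\Big)\;,\qquad\theta=\pi\;.
\]
Here $\lambda>0$ is the squared gauge coupling. The hopping parameter $\kappa$ is the inverse coupling of the sigma model. The remaining definitions are in Section~\ref{sec:model}. The sigma model field is $\bn_x=(\phi_x,\vec\sigma\phi_x)\in S^2$, where $\vec\sigma$ denotes the Pauli matrices, and its two-point function is
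\[
G_L(x)=\langle\bn_0\cdot\bn_x\rangle_L\;.
\]
We will see that $0\le G_L\le1$, so that $G_L$ has pointwise limits along subsequences. Our main result is the following.

\begin{theorem}\label{thm:main}
For every $\lambda>0$ there exists $\kappa_0$ such that the following holds for all $\kappa\ge\kappa_0$.
\begin{enumerate}
\item[(a)] For every $L\ge128$ divisible by $8$,
\[
\sum_{x\in\Lambda\,:\,|x|\ge L/24}G_L(x)\ge10^{-6}\;.
\]
In particular, $G_L(x)\ge10^{-6}L^{-2}$ for some $x$ with $|x|\ge L/24$.
\item[(b)] Every subsequential limit $G$ of $G_L$ as $L\to\infty$ has infinite correlation length:
\[
\limsup_{|x|\to\infty}|x|^{-1}\log G(x)=0\;.
\]
\end{enumerate}
\end{theorem}

We prove part (a) in Section~\ref{sec:torus}, where we also show that the loop expansion contains a macroscopic loop with probability at least $1/40$. Part (b) is proved in Section~\ref{sec:infinite}.

The proof takes place in a positive dual representation by two coupled height functions, one with values in $\Z$ and the other with values in $\Z+\frac12$. Charge conjugation acts by reflecting both heights about a level $t\in\frac12\Z$, and each such reflection has a random-cluster representation. Our key estimate, Proposition~\ref{prop:coupling}, couples the clusters above level $t$ with those below level $t+\frac12$ so that they never cross. Planar duality then produces, on average, a level at which a charge conjugation domain wall can be inserted at no cost (Proposition~\ref{prop:twist}). At $\theta=\pi$, such a wall must carry a long Higgs line.

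The closest earlier results concern the loop $O(2)$ model, which arises from \eqref{eq:model} on the hexagonal lattice if one sets $\lambda=\infty$ and truncates the hopping factor at first order. Its loops are macroscopic for edge weights in $[1/\sqrt2,1]$ \cite{DGPS21,GM21,GL25}. The idea of comparing two percolations at consecutive levels comes from Glazman--Lammers \cite{GL25} and Lammers \cite{Lam22}, and the use of a trivalent graph comes from \cite{Lam22}. Their arguments rest on planar interactions and on the FKG inequality. In our model, loops cross, the electric field is unbounded, and no FKG inequality is known. Macroscopic loops were obtained without FKG, by a different method, in \cite{CGHP20}. Reflection clusters for height functions appear in \cite{She05,CP20}, and height functions with Bessel weights are studied in \cite{EL23}. The parity argument in Lemma~\ref{lem:anomaly} is modelled on \cite{AN94}, and the passage from twisted partition functions to correlations is in the spirit of \cite{TY85}.

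\begin{remark}
The predicted decay is $|x|^{-1}$ up to a logarithm. We do not obtain this exponent or the scaling limit, and we do not show that charge conjugation is unbroken in every infinite volume state. We use that the plaquettes are triangles and that $|\phi_x|=1$, so the square lattice and quartic potentials are not covered. A lower bound on $\kappa$ is expected to be necessary \cite{SGG20}.
\end{remark}

\subsection{Notation}

We write $\mbi=\sqrt{-1}$ and $a\vee b=\max\{a,b\}$. The inner product on $\C^2$ is antilinear in its first argument. We assume $\kappa\ge1$ throughout. The modified Bessel functions $I_k=I_{-k}$ are defined by $e^{J\cos\psi}=\sum_{k\in\Z}I_k(J)e^{\mbi k\psi}$. For $J>0$ they are positive and decreasing in $|k|$. The recurrence $I_k-I_{k+2}=2(k+1)I_{k+1}/J$ gives the first of the following relations, valid for $k\ge0$; the second is classical:
\begin{equation}\label{eq:bessel}
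1\vee\frac{2(k+1)}{J}\le\frac{I_k(J)}{I_{k+1}(J)}\le1+\frac{2(k+1)}{J}\;,\qquad JI_k'=kI_k+JI_{k+1}\;.
\end{equation}

\section{The model and its dual representations}\label{sec:model}

Let $\mathbb{L}=\Z+e^{\mbi\pi/3}\Z\subset\C$ be the triangular lattice. For $L\ge128$ divisible by $8$, let $\Lambda$ be its quotient by the periods $\varpi_1=L$ and $\varpi_2=\mbi\sqrt3L/2$. It has $L^2$ vertices, and $|x|$ denotes the distance to $0$ on the torus. The plaquettes are the triangles, oriented anticlockwise. We write $e=xy$ for an edge with endpoints $x,y$, and $e=pq$ for the same edge, or its dual edge, when it separates the plaquettes $p,q$. The dual graph is trivalent. A gauge field is a family $g_{xy}=\bar g_{yx}\in U(1)$, and $g(\partial p)$ is its product around $p$. In \eqref{eq:model}, $\mathrm{d}g$ and $\mathrm{d}\phi$ are the uniform probability measures.

\subsection{Height functions}

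We first recall the dual representation of \cite{GGS18,SGG20}. Let $w(E)=e^{-\lambda E^2/2}$. By Poisson summation,
\[
Q(z)\propto\sum_{E\in\Z+1/2}w(E)z^{E+1/2}\;.
\]
Let $r^i_x=|\phi^i_x|$ for the flavours $i=1,2$. Under $\mathrm{d}\phi$, the variables $s_x=(r^1_x)^2$ and the phases of $\phi^i_x$ are independent and uniform. We write $\mathrm{d}r=\prod_x\mathrm{d}s_x$ and $J^i_{xy}=\kappa r^i_xr^i_y$.

Expand each hopping factor in Bessel functions and integrate out the phases and $g$. What remains is a sum over half-integers $E_p$, called the electric field, and divergence-free integer flows $k^1,k^2$ such that
\begin{equation}\label{eq:gauss}
k^1_{xy}+k^2_{xy}=E_q-E_p
\end{equation}
whenever $p$ is to the left and $q$ to the right of $(x,y)$. The weight is
\begin{equation}\label{eq:W}
W=\prod_pw(E_p)\prod_e\prod_{i=1,2}I_{k^i_e}(J^i_e)\;,
\end{equation}
and we let $Z=\sum\int W\mrd r>0$.

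For an integer $a\ne0$, let $Y(\bn)=(\phi^1\bar\phi^2)^{|a|}$, which is a function on $S^2$ with mean zero and $|Y|\le1$. For $x\neq y$, the same computation gives
\begin{equation}\label{eq:sources}
\langle Y(\bn_x)\overline{Y(\bn_y)}\rangle_L=\frac1Z\sum\int W\,(r^1_xr^2_xr^1_yr^2_y)^{|a|}\mrd r\;.
\end{equation}
The sum is now over $(E,k^1,k^2)$ satisfying \eqref{eq:gauss} for which $k^1$ has divergence $a$ at $x$, $-a$ at $y$, and zero elsewhere. The sign of $a$ is immaterial, as one sees by negating $(E,k^1,k^2)$.

A \emph{height function} is a map $h=(h^1,h^2)$ from the plaquettes of $\mathbb{L}$ to $\Z\times(\Z+\frac12)$. We set
\[
E=h^1-h^2\;,\qquad m=\tfrac12(h^1+h^2)\;,\qquad k^1_{xy}=h^1_q-h^1_p\;,\qquad k^2_{xy}=h^2_p-h^2_q\;,
\]
with $p,q$ as in \eqref{eq:gauss}. A \emph{shift} adds the same integer to all the values of $h^1$ and $h^2$.

For $\eps\in\{\pm\}^2$, a function is called $\eps$-periodic if translation by $\varpi_\alpha$ multiplies it by $\eps_\alpha$ for $\alpha=1,2$. Let $\Omega_\eps$ be the set of height functions, modulo shifts, for which $E,k^1,k^2$ are $\eps$-periodic. With $r$ periodic and the products in \eqref{eq:W} taken over the torus, define
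\[
Z_\eps[F]=\sum_{h\in\Omega_\eps}\int F\,W\mrd r\;,\qquad Z_\eps=Z_\eps[1]\;.
\]
Then $Z_{++}=Z$, and we denote the corresponding probability measure by $\P$. The other three partition functions describe boundary conditions twisted by charge conjugation. Finally, $Z_0$ is the contribution to $Z$ of those $h$ which are themselves periodic, and $\P_0$ is $\P$ conditioned on this event.

\subsection{Loop expansion}\label{subsec:loops}

Given $(h,r)$, we sample loops as follows. For every edge $xy$ and flavour $i$, draw $n$ arrows from $x$ to $y$ and $n'$ arrows from $y$ to $x$, where $n-n'=k^i_{xy}$, with probability
\[
\frac{(J/2)^{n+n'}}{n!\,n'!\,I_{n-n'}(J)}\;,\qquad J=J^i_{xy}\;.
\]
Order the arrows on each oriented edge uniformly at random. At each vertex, match the incoming and the outgoing arrows of each flavour uniformly at random.

Let $n_{xy}$ be the total number of arrows from $x$ to $y$, let $d^i_x$ be the number of arrows of flavour $i$ that enter $x$, and put $d_x=d^1_x+d^2_x$. Given the arrows and their flavours, the $s_x$ are independent with law $\mathrm{Beta}(d^1_x+1,d^2_x+1)$. Integrating them out, we find that $E$ and the flavoured loops have weight
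\begin{equation}\label{eq:loopweight}
\prod_pw(E_p)\prod_{(x,y)}\frac{(\kappa/2)^{n_{xy}}}{n_{xy}!}\prod_x\frac{1}{(d_x+1)!}\;,
\end{equation}
subject to $n_{xy}-n_{yx}=E_q-E_p$. This does not involve the flavours. Hence, given $E$ and the loops, the flavours of the loops are independent and uniform. We write $x\leftrightarrow y$ if some loop visits both $x$ and $y$.

\begin{lemma}\label{lem:twopoint}
For $x\ne y$,
\[
\tfrac13\P(x\leftrightarrow y)\le G_L(y-x)\le\P(x\leftrightarrow y)\;,\qquad
|\langle Y(\bn_x)\overline{Y(\bn_y)}\rangle_L|\le\P(x\leftrightarrow y)\;.
\]
\end{lemma}

\begin{proof}
Expand the hopping factors in \eqref{eq:model} in power series and integrate out $g$. At each vertex other than $x,y$, apply Wick's rule on the sphere \cite[Sec.~3.1]{CC22}, which reads
\[
\int_{S^3}\prod_{l=1}^d(v_l,\phi)(\phi,v_l')\mrd\phi=\frac1{(d+1)!}\sum_{\sigma\in\mathfrak{S}_d}\prod_{l=1}^d(v_l,v'_{\sigma(l)})\;.
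\]
Each resulting term is a positive multiple of $|(\phi_x,\phi_y)|^{2j}$, where $j$ is the number of paths from $x$ to $y$. Indeed, there are equally many paths from $y$ to $x$, a path that returns to its starting point gives $1$, and a closed loop gives $2$. By the same rule at $x$ and $y$, the integral of the term is the total weight \eqref{eq:loopweight} of its completions to flavoured loops. Let $N$ be the number of passages of the loops from $x$ to $y$. Since $|(\phi_x,\phi_y)|^2=(1+\bn_x\cdot\bn_y)/2$ is uniform on $[0,1]$ under $\mathrm{d}\phi$, we obtain
\[
\langle f(\bn_x,\bn_y)\rangle_L=\sum_{j\ge0}\P(N=j)\,(j+1)\int f\,|(\phi_x,\phi_y)|^{2j}\mrd\phi_x\mrd\phi_y\;.
\]
In particular, $G_L(y-x)=\E[N/(N+2)]$. For $f=Y\otimes\bar Y$, the term $j=0$ vanishes. Both claims follow.
\end{proof}

\subsection{Reflection positivity}

A \emph{mirror} is a horizontal or vertical line through a vertex. We attach \emph{boundary data} to each mirror in such a way that $W$ factorises across it.

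A horizontal mirror is a union of edges. For each of these edges and each flavour, we introduce a \emph{midpoint height} $c$ through the identity
\[
I_{h_p-h_q}(J)=\sum_{c\in h_p+\Z}I_{h_p-c}(J/2)\,I_{c-h_q}(J/2)\;,
\]
and assign one factor to each side. The boundary data are the midpoint heights, modulo shifts, and the values of $r$ on the mirror.

A vertical mirror bisects certain plaquettes and edges. For a bisected edge $xx'$, every term in the power series of $I_k(\kappa r^i_xr^i_{x'})$ has the form $\psi(r^i_x)\psi(r^i_{x'})$, and we assign one factor to each side. We also assign $w(E_p)^{1/2}$ to each side for every bisected plaquette $p$. The boundary data are the heights of the bisected plaquettes, modulo shifts, the values of $r$ on the mirror, and the indices of the chosen terms.

In both cases, $-\xi$ is obtained from the boundary data $\xi$ by negating the heights. This preserves the natural product of counting and Lebesgue measures. The next lemma is a form of reflection positivity \cite{FILS78}.

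\begin{lemma}\label{lem:RP}
Let $S$ be a strip bounded by two mirrors which are perpendicular to $\varpi_\alpha$ and differ by $\varpi_\alpha/2$. Let $F$ be a $[0,1]$-valued, shift invariant function of the configuration in $S$, including the boundary data. If $\eps_\alpha=+$ and $\eps'$ is obtained from $\eps$ by changing this sign, then
\begin{equation}\label{eq:RP1}
Z_{\eps'}[F]^2\le Z_\eps\,Z_\eps[F]\;.
\end{equation}
Furthermore, if $\vartheta$ is the reflection in one of the two mirrors, then
\begin{equation}\label{eq:RP2}
\E[F]^2\le\E[F\cdot F\circ\vartheta]\;.
\end{equation}
\end{lemma}

\begin{proof}
Let $K_F(\xi,\xi')$ be the total weight, multiplied by $F$, of the configurations in $S$ with boundary data $\xi,\xi'$. A full configuration amounts to a pair of configurations, in $S$ and in its mirror image, with matching boundary data. Hence
\[
Z_\eps[F]=\int K_FK_1\;,\qquad Z_\eps[F\cdot F\circ\vartheta]=\int K_F^2\;,\qquad Z_{\eps'}[F]=\int K_F(\xi,\xi')K_1(-\xi,\xi')\;.
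\]
Both claims follow from the Cauchy--Schwarz inequality and $0\le K_F\le K_1$.
\end{proof}

\section{Reflection clusters}\label{sec:clusters}

In this section, we prove the estimate on which both parts of Theorem~\ref{thm:main} rely.

We regard $h$ as a function on the two-layer graph with sites $(p,i)$. Its \emph{bonds} are the pairs $(e,i)$, which join $(p,i)$ to $(q,i)$ for $e=pq$, and the rungs, which join $(p,1)$ to $(p,2)$. Each bond $vv'$ contributes to $W$ a factor $f(h_v-h_{v'})$, where $f$ is even and decreasing in the modulus of its argument. For $t\in\frac12\Z$ and $u=|h-t|$,
\begin{equation}\label{eq:FK}
f(h_v-h_{v'})=f(u_v+u_{v'})+\big(f(u_v-u_{v'})-f(u_v+u_{v'})\big)\mathbf{1}\{(h_v-t)(h_{v'}-t)>0\}\;.
\end{equation}
Given $(h,r)$, we declare the bonds closed or open independently, with probabilities proportional to the first and the second term. This defines a percolation $\omega_t$. The sign of $h-t$ is constant on its clusters. The joint weight of $(h,r,\omega_t)$ is unchanged if $h$ is replaced by $2t-h$ on a union of clusters. Let $B^\pm_t$ be the set of dual edges $e$ such that, for some $i$, the bond $(e,i)$ is open in $\omega_t$ and $\pm(h-t)>0$ at its ends.

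We treat two settings at once. In the first, the measure is $\P_0$ and $D$ is the set of all plaquettes of the torus. In the second, the measure is $\P$ and $D$ is a set of plaquettes of $\mathbb{L}$ of diameter at most $L/4$. In both, we fix the shift by requiring $m_{p_0}=\pm\frac14$ for some given $p_0\in D$, and we restrict $B^\pm_t$ to the edges with both plaquettes in $D$.

\begin{proposition}\label{prop:coupling}
For every $\lambda>0$ there exists $\kappa_0$ such that, in either setting, for all $\kappa\ge\kappa_0$ and $t\in\frac12\Z$, there is a coupling of $B^+_t$ and $B^-_{t+1/2}$ in which they are disjoint.
\end{proposition}

For the rest of the section, the constants $c,C>0$ depend only on $\lambda$.

\subsection{Marks}

Let $\tau=t+\frac14$, and call $z_p=|m_p-\tau|$ the \emph{depth} of $p\in D$. For an edge $e=pq$ of $D$, set
\[
b_e=z_p+z_q+|E_p|+|E_q|\;,\qquad \pi^i_e=(1+2b_e/J^i_e)^{-b_e}\;.
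\]
Note that $b_e\ge1\vee|k^i_e|$. For a sign $\sigma$, call the bond $(e,i)$ \emph{$\sigma$-active} if $\sigma(h-\tau)>0$ at both of its ends. Given $(h,r)$, each $\sigma$-active bond receives a \emph{$\sigma$-mark} with probability $1-\pi^i_e$, independently.

At either of the levels $\tau\pm\frac14$ we have $u_v+u_{v'}\le b_e$ for the ends of $(e,i)$. By \eqref{eq:bessel}, the bond is therefore closed with probability at least $\pi^i_e$. So the edges with a $+$ mark stochastically dominate $B^+_t$, and those with a $-$ mark dominate $B^-_{t+1/2}$. It suffices to couple these two sets of edges so that they are disjoint.

We do this conditionally on a version of $h$ from which the large values of $E$ have been removed. If $|E_q|\ge\frac32$, the \emph{move at $q$} brings each of $h^1_q$ and $h^2_q$ one unit towards the other, at $q$ and at its periodic copies. It preserves $m$. Let $K\ge3$ be a constant to be chosen. Define $\hat h$ by repeating the move at every $q$ with $|E_q|>K$ until $|E_q|=\frac12$. Call flavour $1$ \emph{dominant} at $x$ if $s_x\ge\frac12$, and call flavour $2$ dominant otherwise. Let $\mcG$ be the $\sigma$-algebra generated by $\hat h$ and the dominant flavours.

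The depths are $\mcG$-measurable. Order the plaquettes of $D$ by non-decreasing depth, and let $\mcE_p$ be the set of edges that join $p$ to an earlier plaquette. These sets partition the edges of $D$.

Fix $p\in D$ and a sign $\sigma$, and put $V=K\vee z_p$. A bond $(e,i)$ is \emph{revealed} if both plaquettes of $e$ come before $p$. Let $\nu$ be the law of $(h,r)$ conditioned on $\mcG$ and on which of the revealed bonds are $\sigma$-marked. On the given atom of $\mcG$, its density is proportional to $W\prod\Phi$. Here the product is over revealed bonds, and each factor $\Phi$ is one of $0,1,\pi^i_e,1-\pi^i_e$. Which of these occurs depends only on the prescribed mark and on whether the bond is $\sigma$-active.

\subsection{Estimates on the conditioned measure}

For any $h$ with the given values of $m$, let $\bar\nu(h)$ be the integral of $W\prod\Phi$ over all $r$ with the given dominant flavours. If $\bar\nu(h)>0$, let $\nu_h$ be the corresponding probability measure on $r$. Let $\mcN(q)$ be the set of the $13$ plaquettes that share a vertex with $q$, and define
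\[
T_q=V+\sum_{q'\in\mcN(q)}|E_{q'}|\;.
\]
We say that $q$ is \emph{$\eta$-regular} if, for both flavours $i$, every side $e$ of $q$ and both endpoints $x$ of $e$,
\begin{equation}\label{eq:regular}
(r^i_x)^2\ge\frac{\eta}{T_q}\cdot\frac{|k^i_e|+1}{|k^i_e|+\kappa}\;.
\end{equation}
This implies $(r^i_x)^2\ge\eta/(\kappa T_q)$ and $J^i_e\ge\eta/T_q$.

\begin{lemma}\label{lem:radial}
For all $\eta\in(0,1)$ and $q$, we have $\nu_h(q\text{ is not }\eta\text{-regular})\le C\eta$.
\end{lemma}

\begin{proof}
Fix a vertex $x$ of $q$ and a flavour $i$, condition on $r$ away from $x$, and write $T=T_q$. If $i$ is dominant at $x$, then \eqref{eq:regular} holds because $T\ge2$. Otherwise $s=(r^i_x)^2$ ranges over $(0,\frac12)$. Each of the twelve bonds over the edges at $x$ contributes to its density a factor $\Gamma(J)=I_k(J)\Phi$. Here $k\ge0$ is the modulus of the flow, $\Phi\in\{1,\pi,1-\pi\}$, and $\pi=(1+2b/J)^{-b}$. We claim that
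\begin{equation}\label{eq:Gamma}
J^{-k}\Gamma(J)\le\tfrac52\tilde J^{-k}\Gamma(\tilde J)\quad(J\le\tilde J)\;,\qquad
\frac{J\Gamma'(J)}{\Gamma(J)}\le k+J+b\,\mathbf{1}\{\text{revealed}\}\;.
\end{equation}
The second bound follows from \eqref{eq:bessel} and $0\le J\pi'/\pi\le b$. The first is clear unless $\Phi=1-\pi$, since $J^{-k}I_k$ and $\pi$ are increasing.

In the remaining case, write $\pi=e^{-\chi}$. Then $J\chi'\ge-\chi$, so $J\partial_J\log(1-\pi)\ge-\chi/(e^\chi-1)\ge-1$. For $J\ge3b$ we also have $J\partial_J\log(J^{-k}I_k)\ge J^2/(J+2k+2)\ge1$, because $b\ge1\vee k$. Thus $J^{-k}\Gamma$ is non-decreasing on $[3b,\infty)$. On $(0,3b]$ we have $\frac25\le1-\pi\le1$. This proves \eqref{eq:Gamma}.

Let $k_*$ be the sum of $|k^i_e|$ over the six edges at $x$. By \eqref{eq:gauss}, the corresponding sum for the other flavour is at most $k_*+2T$. Plaquettes that come before $p$ have depth at most $V$, so the sum of $b_e$ over the revealed edges at $x$ is at most $12T$. By \eqref{eq:Gamma}, the density of $s$ is therefore of the form $s^{k_*/2}A(s)B(s)$, where
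\[
A(s)\le CA(\tilde s)\quad(s\le\tilde s)\;,\qquad(\log B)'\ge-H\;,\qquad H=k_*+6\kappa+14T\;.
\]
Put $s_0=(k_*+2)/(2H)\le\frac12$. On $(0,s_0]$, the logarithmic derivative of $s^{k_*/2}B(s)$ is at least $k_*/(2s_0)-H=-1/s_0$. So the density at $s$ is at most $C$ times the density at $\tilde s$ whenever $s\le\tilde s\le s_0$. It follows that $s\le\eta s_0$ has probability at most $C\eta$. Finally, $s_0$ is increasing in $k_*$, whence
\[
s_0\ge\frac{|k^i_e|+1}{40T(|k^i_e|+\kappa)}
\]
for every edge $e$ at $x$. A union bound over $x$ and $i$ completes the proof.
\end{proof}

We fix $\eta_0$ for which the bound in Lemma~\ref{lem:radial} is at most $\frac12$.

\begin{lemma}\label{lem:move}
Let $h'$ be obtained from $h$ by the move at $q$. Suppose that $q$ is not one of the plaquettes before $p$, or that $|E_q|\ge2V+3$. Then
\[
\frac{\bar\nu(h')}{w(E'_q)}\ge c\,T_q^{-12}\,\frac{\bar\nu(h)}{w(E_q)}\;,
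\]
where $T_q$ is computed for $h$.
\end{lemma}

\begin{proof}
We may assume $\bar\nu(h)>0$. By the choice of $\eta_0$, it is enough to compare the integrands when $q$ is $\eta_0$-regular for $h$. Write $T=T_q$, and consider a side $e=qq'$. The increments $\Delta_i=h^i_q-h^i_{q'}$ satisfy $|\Delta_1-\Delta_2|\le T$, and the move changes them by one unit in opposite directions. Let $k_i=|\Delta_i|$. By \eqref{eq:bessel}, \eqref{eq:regular} and $J\le\kappa$, the factor $I_{k_i}(J^i_e)$ is multiplied by at least
\[
\frac{c\kappa}{T(k_i+\kappa)}\quad\text{if $k_i$ increases}\;,\qquad\frac{k_i+\kappa}{2\kappa}\quad\text{if $k_i$ decreases}\;.
\]
If exactly one of $k_1,k_2$ increases, the product of these bounds is at least $cT^{-2}$, since $|k_1-k_2|\le T$. If both increase, then $\Delta_1\Delta_2\le0$, so $k_1+k_2\le T$ and the product is at least $cT^{-4}$. If both decrease, it is at least $\frac14$. The three sides together give at least $cT^{-12}$.

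The factors $\Phi$ depend on $h_q$ only if $q$ comes before $p$. In that case $|E'_q|/2>V\ge z_q$, so both heights at $q$ stay on their side of $\tau$ and the active bonds are unchanged. For a side $e$ of $q$, the number $b_e\ge5$ decreases by $2$. Hence $\pi^i_e$ increases. By the concavity of $\log(1+x)$ and $1-e^{-x}$, the quantity $1-\pi^i_e$ is multiplied by at least $((b_e-2)/b_e)^2\ge\frac19$.
\end{proof}

\begin{lemma}\label{lem:tails}
For every plaquette $q$ and every $n\ge2V+3$,
\begin{equation}\label{eq:tail1}
\nu(|E_q|\ge n)\le Ce^{-\lambda n}\;.
\end{equation}
If $K\ge C$, then furthermore
\begin{equation}\label{eq:tail2}
\nu(|E_p|>V)\le e^{-\lambda V^2/4}\;.
\end{equation}
\end{lemma}

\begin{proof}
Let $\psi(n)=\max_q\nu(|E_q|\ge n)$. Consider the event that $|E_q|\ge n$ and $|E|<2n$ on $\mcN(q)$. On this event $T_q\le27n$, and the move at $q$ is injective and preserves $\hat h$. By Lemma~\ref{lem:move}, the event has probability at most $Cn^{12}e^{-2\lambda(n-1)}$. Hence
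\[
\psi(n)\le13\,\psi(2n)+Ce^{-\lambda n}\;.
\]
The torus is finite and we have conditioned on an event of positive probability, so $\psi$ has a Gaussian tail with some non-uniform constant. Thus $13^l\psi(2^ln)\to0$, and iteration gives \eqref{eq:tail1}.

Now suppose that $|E_p|=n>V$ and $|E|<V^2$ on $\mcN(p)$. Repeat the move at $p$ until $|E_p|=\frac12$. This takes at most $n$ steps, during which $T_p\le14V^2$. The final configuration has the same $\hat h$, because $n>K$, and the map is injective for each value of $E_p$. By Lemma~\ref{lem:move} and \eqref{eq:tail1},
\[
\nu(|E_p|>V)\le Ce^{-\lambda V^2}+2\sum_{n\in\Z+\frac12,\;n>V}(CV^{24})^n\,\frac{w(n)}{w(1/2)}\;.
\]
This implies \eqref{eq:tail2} when $V\ge K$ is large.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:coupling}}

Let $P^\sigma$ be the probability, under the conditioning that defines $\nu$, that some bond over $\mcE_p$ is $\sigma$-marked.

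We first bound $P^\sigma$ away from $1$. If $K$ is large, Lemmas~\ref{lem:radial} and~\ref{lem:tails} show that, with $\nu$-probability at least $\frac14$, we have $|E|\le3V$ on $\mcN(p)$ and $p$ is $\eta_0$-regular. On this event, $b_e\le8V$ and $J^i_e\ge\eta_0/(40V)$ for $e\in\mcE_p$. There are at most six bonds over $\mcE_p$, so for both signs
\begin{equation}\label{eq:good}
P^\sigma\le1-\delta(V)\;,\qquad\delta(V)=\tfrac14(1+CV^2)^{-48V}\;.
\end{equation}
We now fix $K$ so large that, in addition, $e^{-\lambda V^2/4}\le\delta(V)/2$ for all $V\ge K$.

Since $p$ is a triangle, one flavour $j$ is dominant at two or three of its vertices. Let $i$ be the other flavour, and let $\sigma_p$ be the sign of $\hat h^i_p-\tau$. This sign is $\mcG$-measurable. We claim that, for $\kappa$ large,
\begin{equation}\label{eq:bad}
P^{-\sigma_p}\le\delta(V)\;.
\end{equation}
Let $\sigma=-\sigma_p$, and suppose first that $z_p>K$. Then $V=z_p$, and $\sigma_p$ is the sign of $m_p-\tau$. A bond at $p$ can be $\sigma$-active only if $|E_p|>2V$. So \eqref{eq:bad} follows from \eqref{eq:tail2}.

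Suppose next that $z_p\le K$, so that $V=K$. With probability at least $1-\delta(K)/2$ we have $|E_p|\le K$. Then $h_p=\hat h_p$, and no bond of layer $i$ at $p$ is $\sigma$-active. It remains to consider layer $j$. By Lemmas~\ref{lem:radial} and~\ref{lem:tails}, there are $n$ and $\eta$, depending only on $\lambda$, such that with probability at least $1-\delta(K)/4$ we have $|E|\le n$ on $\mcN(p)$ and $p$ is $\eta$-regular. Every side $e$ of $p$ has an endpoint at which $j$ is dominant. On this event, for $e\in\mcE_p$, we therefore have
\[
b_e\le2K+2n\;,\qquad J^j_e\ge\Big(\frac{\eta\kappa}{2(K+13n)}\Big)^{1/2}\;.
\]
Hence $1-\pi^j_e\le2b_e^2/J^j_e\le\delta(K)/12$ as soon as $\kappa\ge\kappa_0(\lambda)$. Adding these contributions proves \eqref{eq:bad}.

By \eqref{eq:good} and \eqref{eq:bad}, we have $P^++P^-\le1$, whatever marks of the two signs have been revealed. Given $\mcG$, we now sample the two families of marks plaquette by plaquette. At step $p$, the $+$ marks and the $-$ marks over $\mcE_p$ are each drawn from their conditional law given their own past. Since $P^++P^-\le1$, this can be done so that at least one of the two sets is empty. No edge then carries marks of both signs. \qed

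\section{Macroscopic loops on the torus}\label{sec:torus}

In this section, we prove Theorem~\ref{thm:main}(a). From now on, $\kappa\ge\kappa_0$. The first step is a lower bound on the twisted partition functions.

\begin{proposition}\label{prop:twist}
It holds that $Z_{-+}+Z_{+-}+Z_{--}\ge2Z_0$.
\end{proposition}

\begin{proof}
Let $\eps\ne(+,+)$, say $\eps_1=-$, and consider $h\in\Omega_\eps$. Then $h+h(\cdot+\varpi_1)$ is an integer constant $2t$, which is the same in both layers because $E$ is $\eps$-periodic. The function $(h-t)(\cdot+\varpi_2)-\eps_2(h-t)$ is constant and changes sign under translation by $\varpi_1$, so it vanishes. Consequently, $Z_\eps$ is a sum over $t\in\{0,\frac12\}$ and over all $h$ such that $h-t$ is $\eps$-periodic.

For such $h$, the function $u=|h-t|$ is periodic. Expand $W$ using \eqref{eq:FK}, and regard $\eps$ as a character of the first homology group of the torus with coefficients in $\Z_2$. Given $u$, $r$ and the open bonds, the number of admissible $\eps$-periodic choices for the signs of $h-t$ equals the number of periodic choices if $\eps$ is trivial on every open cycle. Otherwise it is zero. A shift of $h$ can be traded for a shift of $t$, so
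\begin{equation}\label{eq:twistformula}
Z_\eps=Z_0\sum_{t\in\frac12\Z}\P_0(\eps\text{ is trivial on every cycle of }\omega_t)\;.
\end{equation}

For a set $B$ of dual edges, let $\rk B\in\{0,1,2\}$ be the dimension of the subspace of homology spanned by its cycles. Every cycle of $\omega_t$ projects to a cycle of $B^+_t$ or of $B^-_t$. There are three non-trivial characters that are trivial on a subspace of dimension $0$, and there is one for a subspace of dimension $1$. So at least $2-\rk B^+_t-\rk B^-_t$ non-trivial characters are trivial on $\omega_t$.

In a trivalent graph, edge-disjoint cycles are vertex-disjoint. Thus disjoint sets of dual edges span subspaces that are orthogonal for the intersection form, and this form is non-degenerate. Proposition~\ref{prop:coupling} now yields
\[
\E_0\rk B^+_t+\E_0\rk B^-_{t+1/2}\le2\;.
\]
Inserting these two facts in \eqref{eq:twistformula}, we obtain for every integer $M\geq 1$
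\[
\frac{Z_{-+}+Z_{+-}+Z_{--}}{Z_0}\ge\sum_{|t|\le M}\E_0\big[\rk B^-_{t+1/2}-\rk B^-_t\big]=\E_0\rk B^-_{M+1/2}-\E_0\rk B^-_{-M}\;.
\]
As $M\to\infty$, with probability tending to one, $B^-_{M+1/2}$ contains every edge and $B^-_{-M}$ is empty. The right-hand side therefore tends to $2$.
\end{proof}

The construction of Section~\ref{subsec:loops} also applies to $h\in\Omega_\eps$. We sample the arrows and matchings on a fundamental domain and extend them to $\mathbb{L}$, reversing the arrows upon translation by $\varpi_\alpha$ if $\eps_\alpha=-$. They form \emph{trajectories} in the plane, which are closed or infinite. The next lemma is where the value $\theta=\pi$ is decisive.

\begin{lemma}\label{lem:anomaly}
If $\eps\ne(+,+)$, then some trajectory is infinite.
\end{lemma}

\begin{proof}
Suppose that all trajectories are closed. There are finitely many of them up to translation, so their diameters are bounded. By \eqref{eq:gauss}, the sum of $E_p$ and of the winding numbers of all trajectories around $p$ does not depend on $p$. This constant is $\eps$-periodic and hence zero. But it belongs to $\Z+\frac12$.
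\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Let $\rho=L/12$, and let $A$ be the event that some trajectory contains two points at distance at least $\rho$. We first show that $\P(A)\ge1/40$.

Suppose that $\eps_\alpha=-$ for exactly one $\alpha$, and take a strip $S$ as in Lemma~\ref{lem:RP}. Let $F$ be the conditional probability, given $(h,r)$, that some piece of trajectory with endpoints at least $\rho$ apart lies in $S$, at distance at least $2$ from its boundary. By Lemma~\ref{lem:anomaly}, the twisted configuration always contains a piece with endpoints at least $\rho$ apart that lies in a disc of radius $\rho+1$. Since $2(\rho+3)\le|\varpi_\alpha|/4$, the disc lies with the required margin in a translate of $S$ by a multiple of $\varpi_\alpha/4\in\mathbb{L}$. There are four such translates modulo $\varpi_\alpha$. By translation invariance and \eqref{eq:RP1},
\[
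Z_\eps\le4Z_\eps[F]\le4Z\,\P(A)^{1/2}\;.
\]
Moreover, \eqref{eq:RP1} with $F=1$ gives $Z_{--}\le Z_{-+}$.

If $A$ fails in the untwisted model, then all loops are contractible and $h$ is periodic. Hence $Z_0\ge Z(1-\P(A))$. Proposition~\ref{prop:twist} now gives $1-\P(A)\le6\,\P(A)^{1/2}$, and so $\P(A)\ge1/40$.

On $A$, some loop contains a self-avoiding path with endpoints at least $\rho$ apart that lies in a disc of radius $\rho+1$. Its first and last $\lceil\rho/4\rceil$ vertices provide at least $\rho^2/8$ ordered pairs with $x\leftrightarrow y$ and $|x-y|\ge\rho/2$. By translation invariance and Lemma~\ref{lem:twopoint},
\[
\sum_{|x|\ge L/24}G_L(x)\ge\frac13\cdot\frac1{40}\cdot\frac{\rho^2}{8L^2}>10^{-6}\;.\qedhere
\]
\end{proof}

\section{The infinite volume limit}\label{sec:infinite}

In this section, we prove Theorem~\ref{thm:main}(b). We use Proposition~\ref{prop:coupling} in a square to find two barriers for the reflection clusters at different levels, and we prolong them by reflection positivity. Reflecting the heights across both barriers then produces a shift, and hence a configuration counted in \eqref{eq:sources}. Constants may now depend on $\lambda$ and $\kappa$.

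\begin{lemma}\label{lem:apriori}
Under $\P$, uniformly in $L$, the following holds.
\begin{enumerate}
\item[(i)] The variables $|E_p|$ and $|k^i_e|$, and the moduli of the increments between a plaquette and an adjacent midpoint height, have expectation at most $C$.
\item[(ii)] $\P((r^i_x)^2\le\eta)\le C\eta$ for all $\eta>0$.
\item[(iii)] Given $(h,r)$, a bond $(e,i)$ whose ends are on the same side of $t$, both at distance at least $n/2$ from it with $n\in\mathbb{N}$, is closed in $\omega_t$ with probability at most $(\kappa/2)^n/n!$.
\end{enumerate}
\end{lemma}

\begin{proof}
Constant heights give $Z\ge w(\frac12)^{2L^2}$. Let $X$ be the sum, over the torus, of $|E_p|$ and of the moduli of all increments, with or without midpoints. Dropping all constraints between these variables gives $Z_{++}[e^X]\le C^{L^2}$. Jensen's inequality and translation invariance yield (i). By \eqref{eq:bessel}, the expected number of arrows of flavour $i$ on $e$, given $(h,r)$, is at most $|k^i_e|+\kappa$. So $\E d_x\le C$. The conditional Beta density of $s_x$ is at most $d_x+1$, which proves (ii). Part (iii) follows from \eqref{eq:bessel}.
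\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Suppose that $G_L\to G$ along a subsequence and that $G(x)\le Ce^{-\mu|x|}$ for some $\mu>0$. We take a large integer $R$, then a large integer $l$, and then a large $L$ in the subsequence. The constants $C$ do not depend on $R,l,L$. Given $(h,r)$, the percolations $\omega_t$ are sampled independently.

\medskip\noindent\emph{Step 1: one barrier.}
Let $\square$ be a square of side $R$, parallel to the axes, with no centre of a plaquette on its boundary. Let $D$ consist of the plaquettes within distance $1$ of $\square$. Draw the dual edges as segments, and let $\gamma^\pm_{t,\alpha}$ be the probability that $B^\pm_t\cap\square$ contains a crossing of $\square$ in the direction of $\varpi_\alpha$. By trivalence, crossings in the two directions share an edge. Proposition~\ref{prop:coupling} thus gives $\gamma^+_{t,\alpha}+\gamma^-_{t+1/2,\alpha'}\le1$ for $\alpha\ne\alpha'$. With $M=R^4$, it follows that
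\[
\sum_{|t|\le M}\sum_\alpha\big(1-\gamma^+_{t,\alpha}-\gamma^-_{t,\alpha}\big)\ge\sum_\alpha\big(\gamma^-_{M+1/2,\alpha}-\gamma^-_{-M,\alpha}\big)\ge1\;.
\]
For the last bound we used Lemma~\ref{lem:apriori}: with probability tending to one as $R\to\infty$, all heights in $D$ are at most $R^3$ in modulus, and all the bonds $(e,i)$ in $D$ are open at level $M+\frac12$.

So there are a direction and a level $|t|\le M$ such that, with probability at least $1/(8M+2)$, neither $B^+_t$ nor $B^-_t$ crosses $\square$ in this direction. We call the direction \emph{transverse}, and picture it as pointing upwards. The other direction is \emph{longitudinal}. A level with no transverse crossing by either set is called a \emph{barrier}.

Let $A^1(\square)$ be the event that there is a barrier $t\in\Z$ with $|t-m_{p_0}|\le M+1$, and define $A^2(\square)$ likewise with $t\in\Z+\frac12$. The exchange of flavours
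\[
(h^1,h^2,r^1,r^2)\mapsto(\tfrac12-h^2,\tfrac12-h^1,r^2,r^1)
\]
preserves $\P$ and takes level $t$ to level $\frac12-t$. It therefore interchanges the two events, and each has probability at least $R^{-5}$.

\medskip\noindent\emph{Step 2: two barriers at different levels.}
Let $\square'$ be the image of $\square$ in a longitudinal mirror, lying above $\square$ at a distance between $R$ and $2R$. By \eqref{eq:RP2}, $\P(A^1(\square)\cap A^1(\square'))\ge R^{-10}$. By Lemma~\ref{lem:twopoint} and our assumption, the probability that a loop comes within distance $4$ of both squares is at most $e^{-\mu R/2}$.

Condition on $E$ and on the loops without their flavours, and suppose there is no such loop. By Section~\ref{subsec:loops}, the configurations near the two squares are then independent, and each of them is invariant in law under the exchange of flavours. Hence
\[
\P(A^1(\square)\cap A^2(\square'))\ge R^{-10}-e^{-\mu R/2}\ge R^{-11}\;.
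\]
By Lemma~\ref{lem:apriori}, we can impose two further conditions within distance $10R$ of $\square$ and keep a probability of at least $R^{-12}$.
\begin{enumerate}
\item[(B1)] All increments, including those to midpoints, and all values of $|E|$ and $1/r^i$ are at most $R^{15}$.
\item[(B2)] At the two barrier levels $t\ne t'$, no closed bond $(e,i)$ has both ends on the same side of the level and at distance more than $\log^2R$ from it.
\end{enumerate}
For (B2), note that under (B1) only $R^C$ levels can occur.

\medskip\noindent\emph{Step 3: prolongation.}
Take transverse mirrors $\ell,\ell'$ that cross both squares, are at least $R/2$ apart, and are at distance at least $2$ from the transverse sides of the squares. Consider the four sets $B^\pm_t$ in $\square$ and $B^\pm_{t'}$ in $\square'$. By planar duality, each of them is avoided by a lattice path from $\ell$ to $\ell'$ which stays within distance $1$ of the respective square and meets $\ell\cup\ell'$ only at its endpoints. An endpoint is a vertex or, if the mirrors are vertical, possibly the midpoint of a bisected edge. We call the latter an \emph{end edge}.

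There are at most $R^C$ possibilities for the eight endpoints and for the differences between $t,t'$ and one fixed boundary height on each of $\ell,\ell'$. Fix the most likely possibility. This also fixes the integer $a=2(t-t')\ne0$. Let $A$ be the event, in the strip between $\ell$ and $\ell'$, that:
\begin{itemize}
\item there are levels and paths with these data, each path avoiding its set except possibly at its end edges;
\item (B1) holds for the variables in the strip;
\item on each end edge of the path for a set $B^\pm$, every bond with both ends on the side $\pm$ of the level has an end within $\log^2R$ of the level.
\end{itemize}
Then $\P(A)\ge R^{-C}$, where the last item is ensured by (B2).

Applying \eqref{eq:RP2} $l$ times, we find that $2^l$ successive mirror images of $A$ all occur with probability at least $R^{-C2^l}$. Adjacent images share their boundary data, so their levels agree and their paths join up. Consider an end edge between two adjacent images. By \eqref{eq:bessel}, the conditional probability that it does not belong to the relevant set is at least $e^{-C\log^3R}$, because this probability is a product of at most $4\log^2R$ Bessel ratios, each at least $R^{-C}$. Thus, with probability at least
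\begin{equation}\label{eq:long}
\exp(-C2^l\log^3R)\;,
\end{equation}
the four paths run through all $2^l$ strips and avoid their sets, and (B1) holds in every strip.

\medskip\noindent\emph{Step 4: creating sources.}
Take the rectangle that runs along these strips, stops at distance $10$ from the two extreme mirrors, and extends a distance $10$ below $\square$ and above $\square'$. Let $\mcR$ be a union of plaquettes bounded by a simple circuit that follows this rectangle within distance $2$. Its boundary consists of an upper side, a lower side and two short sides. The upper side is a lattice path between vertices $x,y$ with $|x-y|\ge2^{l-2}R$. Divide $\mcR$ into a lower part $\mcR^-$ and an upper part $\mcR^+$ along a lattice path midway between the squares. The top and bottom \emph{rows} of each part are the plaquettes adjacent to its upper and lower sides. On the event in \eqref{eq:long}, no cluster of $\omega_t$ within $\mcR^-$ meets both its rows, and the same is true of $\omega_{t'}$ within $\mcR^+$.

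We modify $h$ on $\mcR$ in two stages. First, reflect about $t'$ the clusters of $\omega_{t'}$ within $\mcR^+$ that meet its top row. Second, reflect about $t$ all of $\mcR^+$, together with the clusters of $\omega_t$ within $\mcR^-$ that meet its top row. By \eqref{eq:FK}, the joint weight inside $\mcR$ is unchanged, provided that the bond variables in $\mcR^+$ are now read at level $2t-t'$. The new heights are equal to $h$ on the bottom row of $\mcR$ and to $h+a$ on its top row.

Define new flows from the new heights, except on the upper side of $\mcR$, where we keep the old flows. These flows satisfy \eqref{eq:gauss}, and $k^1$ has divergence $\pm a$ at $x$, $\mp a$ at $y$, and zero elsewhere. So the new configuration is one of those counted in \eqref{eq:sources}. Apart from the factors at $x$ and $y$, the only weights that have changed are those on the two short sides. By (B1), these changes multiply the total weight by at least some $c(R)>0$ which does not depend on $l$ or $L$.

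The map is injective on configurations with their bond variables, once we fix the difference between $t$ and the height of one plaquette of the bottom row in the first strip. This difference takes at most $R^C$ values. Summing over the bond variables and using Lemma~\ref{lem:twopoint}, we obtain, after decreasing $c(R)$,
\[
c(R)\exp(-C2^l\log^3R)\le\langle Y(\bn_x)\overline{Y(\bn_y)}\rangle_L\le3G_L(y-x)\;.
\]
For given $R$ and $l$, the vector $y-x$ ranges over a finite set that does not depend on $L$. Letting $L\to\infty$ gives
\[
c(R)\exp(-C2^l\log^3R)\le C\exp(-\mu2^{l-2}R)\;.
\]
If $R$ is so large that $C\log^3R<\mu R/4$, this fails as $l\to\infty$. Hence $G$ does not decay exponentially, and since $G\le1$, the theorem follows.
\end{proof}

\end{document}
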